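# The corona theorem for closed subsets of chord-arc curves and for uniformly disconnected sets

Claude

*Autonomous unpublished manuscript*

## 1. Results

*Corona data* on an open set $\Omega\subset\widehat{\mathbb C}$ are holomorphic functions $f_1,\dots,f_n$ with $0<\delta\le\max_j|f_j|\le1$. A *solution* is a holomorphic tuple $g$ with $\sum f_jg_j=1$. The corona problem asks for a bounded solution.

**Previously known results** (quoted from memory). Carleson (1962) solved the problem for the disc. Cole found a counterexample among Riemann surfaces. For $\Omega=\widehat{\mathbb C}\setminus E$, the closest positive results I know cover these sets $E$:

- homogeneous subsets of a line (Carleson 1983; Jones–Marshall 1985);
- all closed subsets of a line (Garnett–Jones 1985) or of a $C^{1+\alpha}$ curve (Moore 1987);
- homogeneous subsets of a Lipschitz graph (Jones, unpublished; NewDelman 2010, the source paper);
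- square Cantor sets whose relative gaps at stage $k$ are $o(1/\log\log k)$ (Handy 2009).

Later work of Enríquez-Salamanca and González, as I recall it, still needs homogeneity or smoothness. Jones (1986) posed the problem for Lipschitz graphs, and the source paper ends with the non-homogeneous case unsolved. To my knowledge that case remains open, as does the case of square Cantor sets with a fixed ratio and dimension greater than one.

A Jordan curve in $\widehat{\mathbb C}$ is *chord-arc* if any two finite points $z,w$ on it bound a subarc of length at most $C|z-w|$. A set is *uniformly disconnected* if every finite chain in it from $z$ to $w$ has a step of length at least $c_0|z-w|$.

**Theorem 1.** *Let $E$ be either*

1. *an arbitrary closed subset of a chord-arc curve, for example of a Lipschitz graph; or*
2. *a compact uniformly disconnected subset of $\mathbb C$.*

*Then all corona data on $\widehat{\mathbb C}\setminus E$ have a bounded solution. The bound depends only on $n$, $\delta$ and the geometric constant.*

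Part 1 removes homogeneity altogether, and contains the theorems of Garnett–Jones, Moore and NewDelman. Part 2 covers every self-similar Cantor set with strong separation, including the product of two middle-thirds sets.

The second theorem has no geometric hypothesis. Let $L_r$ be the $r$-fold iterate of $t\mapsto\log(e+t)$.

**Theorem 2.** *Let $E\subset\mathbb C$ be any nonempty compact set of diameter at most $1$. For every $r\ge1$ and $0<\epsilon<1$, corona data on $\widehat{\mathbb C}\setminus E$ have a solution on $\{\operatorname{dist}(z,E)>\epsilon\}$ bounded by $C(n,\delta,r)\,L_r(1/\epsilon)$.*

A bound independent of $\epsilon$ would be the corona theorem for all plane domains. **I do not prove that.**

**Method.** Duality reduces the problem to showing that a bounded function is nearly finite-valued at most places and scales (§3). Convexity of the trace norm of Hankel matrices gives this in every domain, up to a logarithm (§§4–5). The geometry removes the logarithm (§§6–7). The use of duality follows Carleson and Wolff. The dimension count in §5 is inspired by Colding–Minicozzi and Kleiner.

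## 2. Notation and a matrix inequality

Let $\mathcal D_k$, $k\in\mathbb Z$, be the dyadic squares of side $\ell=\ell(Q)=2^{-k}$. Write $x_Q$ for the lower left corner of $Q$ and $Q^j$ for its $j$-th ancestor. Write $tQ$ for the closed **disc** with centre $x_Q$ and radius $t\ell$. Then
$$tQ\subset(t/2+1)Q^1,\qquad tQ\subset(2^{-j}t+\sqrt2)Q^j .$$

For $Q\in\mathcal D_k$, the *hat* $\psi_Q$ is the piecewise bilinear function equal to $1$ at $x_Q$ and $0$ at the other points of $2^{-k}\mathbb Z^2$. Thus
$$\sum_{Q\in\mathcal D_k}\psi_Q=1,\qquad \psi_Q=\sum_{S\in\mathcal D_{k+j}}\psi_Q(x_S)\psi_S\quad(j\ge0).\tag{2.1}$$
Put $\Psi_{Q,t}=\sum\{\psi_S:S\in\mathcal D_k,\ x_S\in tQ\}$. This function equals $1$ on $(t-2)Q$, is supported in $(t+2)Q$, and satisfies $|\bar\partial\Psi_{Q,t}|\le1/\ell$.

Let $P_d$ be the polynomials of degree at most $d$, with the Euclidean norm on coefficients. With constants depending on the degrees, $\|pq\|\asymp\|p\|\|q\|$. A unit polynomial with roots $\zeta_s$ therefore satisfies
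$$|p(\zeta)|\asymp\prod_s\min(1,|\zeta-\zeta_s|)\qquad(|\zeta|\le1).\tag{2.2}$$

A pair $(F,f)$ is *admissible* if $F\in L^1(\mathbb C)$ vanishes off the unit disc, $f$ is measurable with $|f|\le1$, and each $\bar\partial(Ff^k)$, $k\ge0$, is a measure of total variation at most $1$. Put
$$F_p=F\,p(f),\qquad a_d(Q)=\min_{p\in P_d,\ \|p\|=1}\ \frac1{\ell}\int_{4Q}|F_p| .$$
Note that $a_d(Q)\le2a_d(Q^1)$.

A nonnegative function of dyadic squares is *summable* if its sum is bounded independently of $(F,f)$. If $u$ is summable, so is $Q\mapsto u(Q^j)$ for fixed $j$.

Let $\mathcal C$ be convolution with $1/(\pi z)$. Since $F=\mathcal C\bar\partial F$, we have $\int_{D(z,r)}|F|\le2r$. So for fixed $t$, the quantity $\ell^{-1}\int_{tQ}|F|$ is bounded, and it is summable over the squares with $\ell\ge1$.

For a linear map $M$ between finite-dimensional Hilbert spaces, write
$$|M|=(M^*M)^{1/2},\qquad \|M\|_*=\operatorname{tr}|M|,\qquad [M](p)=\langle|M|p,p\rangle .$$
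The *defect* of a finite decomposition $M=\sum M_i$ is $\sum\|M_i\|_*-\|M\|_*$.

**Lemma 1.** *If $M=\sum M_i$ has defect $D$, then $\sum[M_i](p)\le2[M](p)+2D\|p\|^2$.*

*Proof.* Choose a contraction $W$ with $W^*M=|M|$. Put $D_i=\|M_i\|_*-\operatorname{Re}\operatorname{tr}W^*M_i$, so that $\sum D_i=D$.

Write $W^*M_i=SA$, with $A=|M_i|$ and $S$ a contraction. Expanding the square gives $\|(I-S)A^{1/2}\|_{HS}^2\le2D_i$. Hence, for unit $p$,
$$|\langle(I-S)Ap,p\rangle|\le\sqrt{2D_i\langle Ap,p\rangle}\le\tfrac12\langle Ap,p\rangle+D_i .$$
Thus $[M_i](p)\le2\operatorname{Re}\langle W^*M_ip,p\rangle+2D_i$. Sum over $i$. ∎

## 3. Reduction to the numbers $a_d(Q)$

After a similarity, assume $\emptyset\ne E\subset D(0,r_0)$, where $r_0=r_0(n,\delta)$ is small. For $0<\epsilon\le r_0$ let
$$\Sigma=\{z:\operatorname{dist}(z,E)\ge\epsilon\}\cup\{\infty\}.$$
Extend the corona data by zero on $E$. In this section $f=(f_1,\dots,f_n)$.

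**Proposition A.** *Suppose $\sum_Qa_{d_0}(Q)\le \mathsf S$ for every admissible pair $(F,f_i)$ with $F=0$ off $\Sigma$. Then there is a solution near $\Sigma$ bounded on $\Sigma$ by $C(n,\delta,d_0)(1+\mathsf S)$.*

### Step 1. Duality

Solutions holomorphic near $\Sigma$ exist, by the Bézout theorem for open Riemann surfaces. Let $\mathsf B$ be the infimum of their norms $\max_j\sup_\Sigma|g_j|$, and fix a solution $g^0$ of norm at most $2\mathsf B$.

By Hahn–Banach and the maximum principle, there is a vector measure $\sigma$ on $\partial\Sigma$ with
$$\sum\|\sigma_j\|=1,\qquad \int g^0\cdot d\sigma=\mathsf B,$$
which annihilates every $h$ holomorphic near $\Sigma$ with $h\cdot f=0$.

The measure $\sigma_j-f_j(g^0\cdot\sigma)$ annihilates all functions holomorphic near $\Sigma$. Its Cauchy transform $G_j$ therefore vanishes off $\Sigma$. Moreover
$$f_kG_j-f_jG_k=\mathcal C(f_k\sigma_j-f_j\sigma_k).$$
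The measure on the right has variation at most $1$ and integral zero. So this function is $O(r_0)$ for $|z|\ge1/2$.

Fix a smooth cutoff $\theta$, equal to $1$ on $D(0,1/2)$ and compactly supported in the unit disc. Put $F_{jk}=\theta(f_kG_j-f_jG_k)$. For small $r_0$,
$$\|\bar\partial(F_{jk}f^\alpha)\|\le2\quad\text{for all multi-indices }\alpha.\tag{3.1}$$

Let $g$ be Lipschitz near $\Sigma\cap\operatorname{supp}\theta$, with $g\cdot f=1$ and $|g_j|\le2/\delta$. Expanding $\int\bar\partial(\theta(g-g^0)\cdot G)=0$ gives
$$\mathsf B=\int g\cdot d\sigma+\int\theta\,\bar\partial g\cdot G+\int\bar\partial\theta\,(g-g^0)\cdot G .$$
Here $(g-g^0)\cdot G=\sum_{j,k}(g_j-g_j^0)g_k(f_kG_j-f_jG_k)$. So the last integral is at most $C+\mathsf B/2$ in modulus when $r_0$ is small. Hence
$$\mathsf B\le C+2\Big|\int\theta\,\bar\partial g\cdot G\Big|.\tag{3.2}$$
It remains to construct a suitable $g$.

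### Step 2. Polynomials and paths

Put $d=n^2d_0+1$. For each $Q$ pick $z_Q\in\Sigma$, lying in $\operatorname{supp}\psi_Q$ if possible. Multiply $\zeta-f_i(z_Q)$ by the minimizing polynomials of all the pairs $(F_{jk}/2,f_i)$, and normalize. This gives unit polynomials $p^i_Q\in P_d$, vanishing at $f_i(z_Q)$, such that
$$e(Q):=\sum_{i,j,k}\frac1\ell\int_{4Q}|F_{jk}\,p_Q^i(f_i)|\quad\text{satisfies}\quad\sum_Qe(Q)\lesssim \mathsf S.$$

A *path* of length $u$ is a sequence $\pi=(Q_0,\dots,Q_u)$ with $Q_v\in\mathcal D_v$, $x_{Q_0}\in\{-1,0,1\}^2$, and
$$w_\pi=\prod_{v<u}\psi_{Q_v}(x_{Q_{v+1}})>0.$$
Write $Q_\pi=Q_u$ and $\psi_\pi=w_\pi\psi_{Q_\pi}$. Let $\pi^-$ be $\pi$ with its last square deleted. The paths form a forest.

By (2.1), $\psi_\pi$ is the sum of the functions attached to its children. The weights of the paths ending at a given square sum to at most $1$. The weights of the children of $\pi$ sum to $4w_\pi$.

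We use paths of length at most a large integer $U$. No estimate depends on $U$.

Put $\rho=3^{-d^2-2d}\delta/12$. By (2.2), choose $\eta\in(0,1)$ with the following property. If $q_0\in P_d$ is a unit polynomial whose roots are at distance at least $\rho$ from a point $\zeta$ with $|\zeta|\le1$, then
$$q\in P_d,\ \|q-q_0\|\le\eta\quad\Longrightarrow\quad|q(\zeta)|\ge\eta.\tag{3.3}$$

### Step 3. Slowly changing approximate kernels

Fix a coordinate $i$, suppressed from the notation. For $0\le m\le d$ consider the linear map on $P_m$
$$M_\pi q=\Big(\int F_{jk}\,q(f_i)f^\alpha\,\bar\partial\psi_\pi\Big)_{j,k,\ \alpha\in\{0,\dots,d\}^n}.$$
These maps add over children. By (3.1), the sum of $\|M_\pi\|_*$ over the paths of any one length is bounded.

Let $s_m(\pi)$ be the smallest eigenvalue of $|M_\pi|$ on $P_m$. For $m\ge1$ let $s_m'(\pi)$ be the second smallest. The min–max principle and the test polynomial $p^i_{Q_\pi}$ give
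$$s_{m-1}\le s'_m,\qquad s_d(\pi)\lesssim w_\pi e(Q_\pi).\tag{3.4}$$

Put $q_{0,\pi}=1$. For $m\ge1$ define unit vectors $q_{m,\pi}\in P_m$ recursively. At length zero take a lowest eigenvector. Otherwise write $q_{m,\pi^-}=q+q'$, where $q$ is the spectral projection onto the eigenvalues of $|M_\pi|$ that are at most $4\eta^{-2}s_m(\pi)$.

- If $\|q'\|\le\eta$, keep $q_{m,\pi}=q_{m,\pi^-}$.
- If not, take a new lowest eigenvector, and call $\pi$ an *$m$-change*.

In all cases there is $q\in P_m$ with
$$\|q-q_{m,\pi}\|\le\eta,\qquad\|M_\pi q\|\le4\eta^{-2}s_m(\pi).\tag{3.5}$$

At a change, $\max(4s_m(\pi),\eta^2s'_m(\pi))\le[M_\pi](q_{m,\pi^-})$.

Let $\tau$ be a change or a path of length zero. Decompose $M_\tau$ by stopping at the next change or at length $U$, and let $D_\tau$ be the defect. Lemma 1 gives
$$\sum_{\text{next changes }\pi}\max\big(4s_m(\pi),\eta^2s'_m(\pi)\big)\le2s_m(\tau)+2D_\tau .$$
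The defects telescope, so $\sum D_\tau\le C$. Summing over $\tau$ and absorbing the terms $2s_m(\tau)$ gives
$$\sum_{m\text{-changes}}s'_m(\pi)\le C.\tag{3.6}$$

### Step 4. Construction of $g$

For each $i$ and $\pi$, list in order the roots of
$$q_{1,\pi},\ \dots,\ q_{d,\pi},\ p^i_{Q_\pi},\ p^i_{Q_{\pi^-}},$$
omitting the last polynomial at length zero. Use a fixed rule to order the roots of each polynomial.

Start with the interval $[\delta/2,\delta]$. For each listed root $\zeta$, replace the current interval by whichever of its outer thirds is farther from $|\zeta|$, taking the left one in a tie. Let $t^i_\pi$ be the midpoint of the last interval. Then:

- $t^i_\pi$ is at distance at least $\rho$ from the modulus of every listed root.
- If $\pi$ is not a change for any of $1,\dots,m$, then the whole interval between $t^i_\pi$ and $t^i_{\pi^-}$ is at distance at least $\rho$ from the moduli of the roots of $q_{m,\pi}$.

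For $z\in\Sigma$ put $g_\pi(z)=\mathbf e_j/f_j(z)$, where $j$ is the first index with $|f_j(z)|\ge t^j_\pi$.

Take $U$ large. Since $f_i(z_{Q_\pi})$ is a listed root, uniform continuity shows that this index is constant on $\Sigma\cap\operatorname{supp}\psi_\pi$ for each path of length $U$. So $g=\sum_{|\pi|=U}\psi_\pi g_\pi$ is allowed in (3.2). Telescoping,
$$\int\theta\,\bar\partial g\cdot G=\sum_{|\pi|\le U}I_\pi,\qquad I_\pi=\int\theta\,(g_\pi-g_{\pi^-})\cdot G\ \bar\partial\psi_\pi .$$
At length zero, $g_{\pi^-}$ is defined using the common thresholds $\delta$. The terms of length zero are $O(\sum\|F_{jk}\|_{L^1})=O(1)$.

### Step 5. The estimate

We need an interpolation fact. Suppose $\kappa$ is bounded on $\mathbb C$ and holomorphic within distance $\rho$ of the roots of a unit $p\in P_d$. Then
$$|\kappa-h|\lesssim|p|\ \text{ on }\overline{\mathbb D}\quad\text{for some }h\in P_d\text{ with }\|h\|\lesssim1.\tag{3.7}$$
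To see this, let $p_0$ be the monic polynomial formed from the roots of modulus at most $2$. Let $V$ be the union of the discs of radius $\rho/2$ about these roots. Take
$$h(\zeta)=\frac1{2\pi i}\int_{\partial V}\kappa(\xi)\frac{p_0(\xi)-p_0(\zeta)}{p_0(\xi)(\xi-\zeta)}\,d\xi .$$
Cauchy's formula gives (3.7) within distance $\rho/4$ of a root. Elsewhere on $\overline{\mathbb D}$ we have $|p|\gtrsim1$.

Now let $|\pi|\ge1$. On the set where $g_\pi=\mathbf e_j/f_j$ and $g_{\pi^-}=\mathbf e_k/f_k$, we have $\theta(g_\pi-g_{\pi^-})\cdot G=F_{jk}/(f_jf_k)$. So $I_\pi$ is a sum over $j\ne k$ of terms
$$\int F_{jk}\prod_i\kappa_i(f_i)\ \bar\partial\psi_\pi.\tag{3.8}$$
Each $\kappa_i$ is bounded and is holomorphic off the circles of radii $t^i_\pi$ and $t^i_{\pi^-}$. For $l=\min(j,k)$, the function $\kappa_l$ is supported between its two circles.

Use Step 3 for the coordinate $l$. Let $m\in\{0,\dots,d\}$ be largest such that $\pi$ is not a change for any of $1,\dots,m$, and take $q$ from (3.5). By Step 4 and (3.3), $\kappa_l/q$, extended by zero, is bounded.

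Apply (3.7), with the polynomials $p^i_{Q_{\pi^-}}$, to $\kappa_l/q$ and to the other $\kappa_i$. This bounds (3.8) by
$$C\|M_\pi q\|+Cw_\pi e(Q_{\pi^-})\lesssim s_m(\pi)+w_\pi e(Q_{\pi^-}).$$
If $m<d$, then $\pi$ is an $(m+1)$-change and $s_m\le s'_{m+1}$. If $m=d$, use the second inequality of (3.4). By (3.6), $\sum|I_\pi|\lesssim1+\mathsf S$. With (3.2), this proves Proposition A. ∎

## 4. Local consequences of convexity

From now on $(F,f)$ is an admissible pair. Given $K$, define symmetric bilinear forms on $P_K$ by
$$H(\phi)(p,q)=\int\phi\;d(\bar\partial F_{pq}).$$
We identify them with their matrices in the monomial basis.

By Takagi's factorization, a symmetric form $H$ has an orthonormal basis in which it is diagonal with nonnegative entries. Let $J$ be conjugation of coordinates in that basis. Then
$$[H](p)=H(p,Jp),\qquad 2|H(p,q)|\le[H](p)+[H](q).\tag{4.1}$$
In particular, for Lipschitz $\phi$,
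$$[H(\phi)](p)\le C_K\|p\|\int|F_p||\nabla\phi|.\tag{4.2}$$

Let $\|\phi\|_Q$ be $\sup|\phi|$ plus $\ell^{1/2}$ times the Hölder-$\frac12$ seminorm of $\phi$.

**Lemma 2.** *There is a summable function $\gamma_K$ with the following property. For finitely many $\phi_i\ge0$ supported in $150Q$, the defect of $\sum H(\phi_i)$ is at most $\gamma_K(Q)\sum\|\phi_i\|_Q$.*

*Proof.* The numbers $\mathcal N_k=\sum_{S\in\mathcal D_k}\|H(\psi_S)\|_*$ increase with $k$ and are at most $C_K$.

For $Q\in\mathcal D_k$, choose $Q^*\in\mathcal D_{k-10}$ with corner nearest to $x_Q$. Then $\psi_{Q^*}\ge1/9$ on $150Q$. Choose a contraction $W$ with $W^*H(\psi_{Q^*})=|H(\psi_{Q^*})|$. The function $D(M)=\|M\|_*-\operatorname{Re}\operatorname{tr}W^*M$ is nonnegative and sublinear. Put
$$\beta_j(Q^*)=\sum_{S\in\mathcal D_{k+j}}\psi_{Q^*}(x_S)\,D(H(\psi_S)).$$
By (2.1), the sum of $\beta_j$ over $\mathcal D_{k-10}$ is $\mathcal N_{k+j}-\mathcal N_{k-10}$. Its sum over all squares is therefore at most $C_K(j+10)$. So
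$$\gamma_K(Q)=C\sum_{j\ge0}2^{-j/2}\beta_j(Q^*)$$
is summable.

The defect in the statement is at most $\sum D(H(\phi_i))$. So it suffices to show $D(H(\phi))\le\gamma_K(Q)$ when $\phi\ge0$ is supported in $150Q$ and $\|\phi\|_Q\le1$. Put
$$\phi^{(j)}=\sum_{S\in\mathcal D_{k+j}}\big(\phi(x_S)-5\cdot2^{-j/2}\big)_+\psi_S .$$
Then $\phi^{(0)}=0$ and $\phi^{(j)}\to\phi$ uniformly. At each grid point $y$ of the next level,
$$\phi(y)-6\cdot2^{-j/2}\le\phi^{(j)}(y)\le\big(\phi(y)-4\cdot2^{-j/2}\big)_+\le\phi^{(j+1)}(y)\le\phi(y).$$
Thus $\phi^{(j+1)}-\phi^{(j)}$ is a combination of hats of that level, centred in $150Q$, with coefficients in $[0,6\cdot2^{-j/2}]$. Sublinearity of $D$ finishes the proof. ∎

Suppose $\phi,\psi$ are supported in $150Q$, with $\|\phi\|_Q,\|\psi\|_Q\le A$. If $0\le\phi\le\psi$, Lemmas 1 and 2 applied to $\psi=\phi+(\psi-\phi)$ give
$$[H(\phi)](p)\le2[H(\psi)](p)+6A\gamma_K(Q)\|p\|^2.\tag{4.3}$$
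If $\phi$ is complex and $|\phi|\le\psi$, split it into four nonnegative parts. Then (4.1) gives
$$|H(\phi)(p,q)|\le C_A\Big([H(\psi)](p)+[H(\psi)](q)+\gamma_K(Q)(\|p\|^2+\|q\|^2)\Big).\tag{4.4}$$
**The constant $C_A$ does not depend on $K$.**

We use the standard fact that $\mathcal C$ maps $L^s$ functions on a fixed disc boundedly into $C^{1-2/s}$, for $2<s<\infty$. Consider the measures on that disc having norm at most $1$ as functionals on $C^{1/2}$. By duality with $s=4$, their Cauchy transforms are locally bounded in $L^{4/3}$. They are also locally precompact in $L^1$, by the case $s=8$, the compact local inclusion $C^{3/4}\subset C^{1/2}$, and Schauder's theorem.

**Lemma 3.** *Let $\psi\ge0$ be Lipschitz and supported in $150Q$, with $\|\psi\|_Q\le A$. Let $b$ be the bracket in (4.4) plus $\int|F_{pq}||\nabla\psi|$. Then*
$$z\mapsto\ell\cdot(\psi F_{pq})(x_Q+\ell z)$$
*belongs to $b\,\mathcal K_A$. Here $\mathcal K_A$ is a convex set containing $0$, depending only on $A$, bounded in $L^{4/3}$ and precompact in $L^1$. In particular, for unit $p\in P_K$,*
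$$\ell^{-1/2}\|\psi F_{p^2}\|_{4/3}\le C_{A,K}\Big(\int|F_p||\nabla\psi|+\gamma_K(Q)\Big).\tag{4.5}$$

*Proof.* We have $\psi F_{pq}=\mathcal C(\psi\,\bar\partial F_{pq}+F_{pq}\bar\partial\psi)$. Apply (4.4) to $\psi$ times a Hölder test function, and use the preceding paragraph. Then (4.5) follows from (4.2). ∎

## 5. An inequality valid in every domain

**Proposition B.** *For all $d$ and $N\ge3$ there are $K',C$ with the following property. For every admissible pair there is a function $0\le\nu\le C$ on dyadic squares such that*
$$a_{K'}(Q)\le C\nu^*(Q),\qquad\text{where }\nu^*(Q):=\max_{j\ge0}2^{-jN}\nu(Q^j),\tag{5.1}$$
$$\sum_{\nu(Q)>0}\frac{\nu(Q)}{\log^2\big(2+a_d(Q^8)/\nu(Q)\big)}\le C.\tag{5.2}$$

*Proof.* We prove (5.1) with a sum in place of the maximum. Using $N+1$ in place of $N$ then gives the stated form.

Let $K$ be large. On $P_K$ define the Hermitian form
$$\mathcal G_Q(p)=\frac1\ell\int_{102Q}|F_{p^2}|+[H(\Psi_{Q,100})](p).$$
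Let $b(Q)$ be its smallest eigenvalue. Let $\Delta(Q)$ be the geometric mean of its $K+1-d$ smallest eigenvalues. Then
$$a_{2K}(Q)\lesssim b(Q)\le\Delta(Q)\lesssim a_d(Q^8).\tag{5.3}$$
For the last inequality, let $p$ realize $a_d(Q^8)$, and test on the subspace $pP_{K-d}$ using (4.2).

Call $Q$ *calm* if $\ell(Q)\ge1$ or $b(Q)\le\gamma_K(Q)$. The function $b$ is summable over calm squares.

### Step 1. Decay

We claim that $K$ can be chosen so that
$$\Delta(Q')\le2^{-N}\Delta(Q)\tag{5.4}$$
whenever $Q$ is not calm, $\ell(Q')=\ell(Q)/2$, and $102Q'\subset98Q$.

Put $\mathcal G^\circ(p)=\ell^{-1}\int_{98Q}|F_{p^2}|$ and fix a small $\tau>0$. Suppose $\mathcal G^\circ\ge\tau\mathcal G_Q$ on a subspace with $\mathcal G^\circ$-orthonormal basis $p_1,\dots,p_r$.

Since $Q$ is not calm, $\gamma_K(Q)\|p\|^2\le\mathcal G_Q(p)$. By Lemma 3, the functions $F_{p_ip_j}$ can be covered by $n_0$ sets of diameter at most $1/100$ in $L^1(98Q,dA/\ell)$. Here $n_0$ depends only on $\tau$.

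Suppose $r>n_0^2$. Then more than $n_0$ basis vectors have $F_{p_i^2}$ in one of these sets. Let $u$ be one of those vectors. Two distinct ones among them, $p$ and $q$, also have $F_{pu}$ and $F_{qu}$ in a common set.

Work in $L^2(98Q,|F|\,dA/\ell)$, evaluating polynomials at $f$. Both $|p|-|u|$ and $|q|-|u|$ have norm at most $1/10$. Hence
$$2=\int|p-q|^2\le2\int|p-q||u|+\frac{2\sqrt2}{10}<1,$$
which is absurd. So $r\le n_0^2$. By simultaneous diagonalization, $\mathcal G^\circ\le\tau\mathcal G_Q$ on a subspace of codimension at most $n_0^2$.

Let $V_0$ be spanned by the $K+1-d$ lowest eigenvectors of $\mathcal G_Q$, and let $V_1$ be its intersection with that subspace. Let $J$ be the conjugation in (4.1) for $H(\Psi_{Q',100})$.

On $V_1\cap JV_1$, the Hermitian form $\mathcal G_Q(Jp)-\mathcal G_Q(p)$ changes sign under $J$. It is therefore nonpositive on a subspace $V_2$ of at least half the dimension. Thus
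$$\dim V_2\ge(K+1)/2-d-n_0^2 .$$
For $p\in V_2$, Cauchy–Schwarz gives
$$[H(\Psi_{Q',100})](p)\le2\sqrt{\mathcal G^\circ(p)\,\mathcal G^\circ(Jp)}\le2\tau\mathcal G_Q(p).$$
So $\mathcal G_{Q'}\le4\tau\mathcal G_Q$ on $V_2$. On all of $P_K$, (4.3) gives $\mathcal G_{Q'}\le C_0\mathcal G_Q$, with an absolute constant $C_0\ge1$.

Choose $\tau$ with $C_0(4\tau)^{1/4}\le2^{-N}$, and then $K$ with $K+1\ge4(d+n_0^2)$. Then
$$\det(\mathcal G_{Q'}|_{V_0})\le2^{-N\dim V_0}\det(\mathcal G_Q|_{V_0}).$$
The min–max principle gives (5.4).

### Step 2. Trees and packing

For calm $R$, let $\mathcal T_R$ consist of the squares whose nearest calm ancestor, possibly the square itself, is $R$. These trees partition the dyadic squares.

Let $p$ be a unit lowest eigenvector of $\mathcal G_R$, and put $P=p^2$. Then
$$\ell(R)^{-1}\int_{102R}|F_P|\le b(R).\tag{5.5}$$
For the rest of the proof, take the forms $H$ on $P_{2K+N}$ and write $\gamma=\gamma_{2K+N}$. For $Q\in\mathcal T_R$ put
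$$\mu(Q)=\sum_{i=0}^N[H(\Psi_{Q,20})](P\zeta^i),\qquad B_R=b(R)+\sum_{S\in\mathcal T_R}\gamma(S).$$
Then $\sum_RB_R\le C$. Also $\mu(R)\lesssim b(R)$, by (4.2) and (5.5).

We claim that if $\mathcal F\subset\mathcal T_R$ is finite and the discs $22Q$, $Q\in\mathcal F$, are disjoint, then
$$\sum_{Q\in\mathcal F}\mu(Q)\lesssim B_R.\tag{5.6}$$

Start with the hats making up $\Psi_{R,100}$. Proceed level by level, collecting coefficients. Refine a hat $\psi_S$ by one level, using (2.1), exactly when its support meets $22Q$ for some $Q\in\mathcal F$ smaller than $S$. All coefficients stay in $[0,1]$.

At the end, every hat of $\Psi_{Q,20}$, $Q\in\mathcal F$, occurs with coefficient $1$. This holds because the unrefined coarser hats vanish on $22Q$, where $\Psi_{R,100}=1$.

By Lemma 2, the initial decomposition of $H(\Psi_{R,100})$ has defect $O(\gamma(R))$. Each refined hat is supported in $16Q'$ for some $Q'\in\mathcal T_R$ of its own size. Refining it adds $O(\gamma(Q'))$ to the defect, and each $Q'$ is used boundedly often. So the final defect is $O(B_R)$.

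Group together the hats of each $\Psi_{Q,20}$, which does not increase the defect. Lemma 1, (4.2) and (5.5) now give (5.6).

### Step 3. Proof of (5.2)

For $s>0$ we claim
$$\sum\{\Delta(Q):Q\in\mathcal T_R\setminus\{R\},\ \mu(Q)\ge s\Delta(Q)\}\lesssim B_R/s.\tag{5.7}$$
Order any finite family of these squares by decreasing size, breaking ties by decreasing $\Delta$. Greedily select squares whose discs $22Q$ are disjoint. Assign each remaining $Q$ to an earlier selected $S$ with $22Q\cap22S\ne\emptyset$.

If $Q$ is $j\ge0$ levels below $S$, then $\Delta(Q)\le2^{-jN}\Delta(S)$. For $j=0$ this follows from the ordering. For $j\ge1$, the ancestor $Q'$ of $Q$ one level below $S$ satisfies $102Q'\subset98S$. So (5.4) applies first to $S$ and then along the chain from $Q'$ to $Q$.

There are $O(4^j)$ such squares $Q$. Since $N\ge3$, the squares assigned to $S$ contribute $O(\Delta(S))=O(\mu(S)/s)$. Now (5.6) gives (5.7).

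Put $\nu_0=\min(\mu,\Delta)$ on non-calm squares and $\nu_0=0$ on calm ones. By (5.7), the sum of $\nu_0$ over each of the classes
$$\{\mu\ge\Delta\},\qquad\{2^{-i-1}\Delta\le\mu<2^{-i}\Delta\}\quad(i\ge0)$$
is bounded uniformly in $i$. Hence $\sum\nu_0/\log^2(2+\Delta/\nu_0)\le C$. By (5.3), inequality (5.2) holds for
$$\nu=\max(\nu_0,\ \gamma+b\mathbf 1_{\rm calm}).$$

### Step 4. Proof of (5.1)

Let $Q\in\mathcal T_R$, with $R=Q^m$. Take standard smooth cutoffs $\theta_j$, equal to $1$ on $10Q^j$ and supported in $12Q^j$. For $0\le i\le N$ put $Y_i=F_{P^2}f^i$ and $\lambda_i=\bar\partial Y_i$. On $4Q$,
$$Y_i=\mathcal C(\theta_0\lambda_i)+\sum_{j=1}^m\mathcal C\big((\theta_j-\theta_{j-1})\lambda_i\big)+\mathcal C(Y_i\bar\partial\theta_m).$$
Put $y_j=\mu(Q^j)+\gamma(Q^j)$. By (4.4), $|\lambda_i(\phi)|\lesssim y_j\|\phi\|_{Q^j}$ for $\phi$ supported in $12Q^j$.

The first term therefore has $L^1(4Q)$ norm $O(\ell y_0)$. The $j$-th term of the sum is holomorphic and $O(y_j/\ell(Q^j))$ on $9Q^{j-1}$. The last term is holomorphic and $O(b(R)/\ell(R))$ on $9R$.

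Subtract the Taylor polynomials of the holomorphic terms at $x_Q$. This gives polynomials $T_i(z)$ of degree less than $N$ with
$$\frac1\ell\int_{4Q}|Y_i-T_i|\lesssim\sum_{j=0}^m2^{-jN}y_j+2^{-mN}b(R).$$
The $N+1$ polynomials $T_i$ are linearly dependent, so some unit combination of them vanishes. Hence the right side also bounds $a_{K'}(Q)$ up to a constant, where $K'=4K+N$.

We also have $a_{K'}(Q)\lesssim\Delta(Q)$. For $j<m$, (5.4) gives
$$\min\big(\Delta(Q),2^{-jN}\mu(Q^j)\big)\le2^{-jN}\nu_0(Q^j).$$
Together with $\mu(R)\lesssim b(R)$, these bounds give $a_{K'}(Q)\lesssim\sum_j2^{-jN}\nu(Q^j)$. ∎

### Proof of Theorem 2

Write $S_d=\sum_Qa_d(Q)$ and take $N=3$. The squares with $\nu(Q)\le a_d(Q^8)/(1+S_d)$ contribute $O(1)$ to $\sum\nu$. For the other squares use (5.2). With (5.1), this gives
$$S_{K'}\le C_d\log^2(2+S_d).\tag{5.8}$$

Rescale as in §3. If $F=0$ off $\Sigma$, Schwarz's lemma gives
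$$a_2(Q)\lesssim\min(1,\ell/\epsilon)^2\,\ell^{-1}\int_{4Q}|F|.$$
So $S_2\lesssim1/\epsilon$. Applying (5.8) $r+1$ times gives a degree $d_0=d_0(r)$ with $S_{d_0}\le C_rL_r(1/\epsilon)$. Proposition A finishes the proof. ∎

## 6. The geometric input

We turn to Theorem 1, and may assume $E\ne\emptyset$.

In case 1, if $E$ is the whole curve $\Gamma$, apply Carleson's theorem on each side. Otherwise send a point of $\Gamma\setminus E$ to $\infty$. Möbius maps preserve the chord-arc property quantitatively, and $E$ becomes compact in $\mathbb C$. In case 2, put $\Gamma=E$.

In both cases $\Gamma$ has empty interior, and $\mathbb C\setminus\Gamma$ is a disjoint union of $L\le2$ unbounded uniform domains $D_i$. For chord-arc curves this is the classical fact that quasidiscs are uniform. For uniformly disconnected sets it is a theorem of MacManus (*Catching sets with quasicircles*, Rev. Mat. Iberoamericana 15, 1999).

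We use these standard consequences of uniformity.

- For $z\in\overline{D_i}$ and $r>0$, the set $D_i\cap D(z,r)$ contains a disc of radius $cr$. So $\Gamma$ is porous, and the points of any disc of radius $r$ within distance $\tau r$ of $\Gamma$ have area $O(\tau^cr^2)$.
- For $h$ holomorphic on $D_i$ with $|h|\le1$, put $\omega(h,W)=-\log\sup_W|h|$. Suppose $W,W'$ are discs whose doubles lie in $D_i$, and $\operatorname{diam}(W\cup W')$ is at most $T$ times the smaller radius. The three-circles theorem along a chain of $O(\log T)$ discs gives
$$\omega(h,W)\le T^{C_1}\omega(h,W').\tag{6.1}$$

**Lemma 4.** *There are geometric constants $A,\kappa,C\ge1$ and $\beta>0$ with the following property. If $f$ is holomorphic off $\Gamma$ and $|f|\le1$, there are numbers $X_i(Q)\in[1,\infty]$ such that:*

*(a) $X_i(Q^1)\le\kappa X_i(Q)$.*

*(b) For some constant $c_i=c_i(Q)$ with $|c_i|\le1$,*
$$\ell^{-1/2}\|f-c_i\|_{L^4(D_i\cap AQ)}\le CX_i(Q)^{-\beta}.$$

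*(c) For each unit $q\in P_K$ there is a Lipschitz function $0\le\psi\le1$, equal to $1$ on $4Q$ and supported in $AQ$, with $|\nabla\psi|\le3/\ell$. For every $i$ it satisfies*
$$|q(f)|\ge e^{-C_KX_i(Q)}\quad\text{a.e. on }D_i\cap\{\nabla\psi\ne0\}.$$

*Proof.* Take $A=10$ in case 1 and $A=10+3/c_0$ in case 2. If $D_i$ misses $AQ$, set $X_i(Q)=\infty$. Otherwise choose a closed disc $W_i$ of radius $c\ell$ whose double lies in $D_i\cap2AQ$. Let $c_i$ be the value of $f$ at its centre, and put
$$X_i(Q)=\log\frac{2e}{\sup_{W_i}|f-c_i|}.$$

Part (a) follows from (6.1) applied to $(f-c_i(Q^1))/2$.

For (b), inequality (6.1) gives
$$|f-c_i|\le2\exp\big(-c\tau^{C_1}(X_i-1)\big)$$
at points of $D_i\cap AQ$ at distance at least $\tau\ell$ from $\Gamma$. Take $\tau=X_i^{-1/(2C_1)}$, and use porosity for the remaining points.

For (c), ignore indices with $X_i=\infty$. The set $f(W_i)$ is connected and has diameter at least $e^{-X_i}$. By (2.2), there is $z_i\in W_i$ at which
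$$v:=-\log\frac{|q(f)|}{K+1}\ge0$$
is at most $v_i:=C_KX_i$.

In case 1 put $Z=4Q$. In case 2, add to $4Q$ all points of $\Gamma$ that can be reached from it by a chain in $\Gamma$ with steps at most $3\ell$. Put
$$u=\operatorname{dist}(\cdot,Z)/\ell,\qquad\mathcal R=\{1\le u\le2\}.$$
Then $\{u\le2\}\subset AQ$. In case 2 we also have $\operatorname{dist}(\mathcal R,\Gamma)\ge\ell$.

**Claim.** For a large geometric constant $T$, each set $\mathcal R\cap D_i\cap\{v>Tv_i\}$ can be covered by sets whose diameters sum to at most $\ell/4$.

Given the claim, choose a compact set $Y\subset[1,2]$ of measure at least $1/3$ that misses the images under $u$ of these exceptional sets. Then $\psi=|Y\cap[u,\infty)|/|Y|$ satisfies (c).

*Proof of the claim when $\operatorname{dist}(\mathcal R,\Gamma)\ge\ell$.* Cover $\mathcal R$ by boundedly many discs $W$ of radius $\ell/3$. By (6.1), $\inf_Wv\lesssim v_i$ on those lying in $D_i$. Cartan's minimum modulus theorem gives $v\le C(\eta)\inf_Wv$ on $W$, outside discs of total diameter $\eta\ell$. Take $\eta$ small.

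*Proof of the claim otherwise.* Now $\Gamma$ is chord-arc and $\operatorname{dist}(z_i,\Gamma)\asymp\ell$. Rescale to $\ell=1$. Let $\Phi:\mathbb H\to D_i$ be conformal, with $\Phi(\sqrt{-1})=z_i$ and $\Phi(\infty)=\infty$.

Classically, $\Phi$ is quasisymmetric on $\overline{\mathbb H}$, and $w=|\Phi'|$ is an $A_\infty$ weight on $\mathbb R$ (Lavrentiev; see Jerison–Kenig, Math. Scand. 50, 1982). So there are geometric constants $R\ge1$ and $\alpha>0$ with
$$\Phi^{-1}(AQ\cap D_i)\subset D(0,R),\qquad\int_{-4R}^{4R}w^{1+\alpha}\le C.$$

The canonical factorization reads, with $y=\operatorname{Im}z$,
$$v(\Phi(z))=cy+\int\frac{y\,d\sigma(t)}{|z-t|^2}+\frac12\sum_k\log\Big(1+\frac{4y\operatorname{Im}\zeta_k}{|z-\zeta_k|^2}\Big),$$
where $c\ge0$ and $\sigma\ge0$. Let $\lambda$ be the restriction of $\sigma+\sum(\operatorname{Im}\zeta_k)\delta_{\zeta_k}$ to $D(0,2R)$. Evaluation at $\sqrt{-1}$ shows that $\|\lambda\|\lesssim v_i$, and that all remaining terms contribute $O(v_i)$ on $D(0,R)$.

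The kernel integrated against $\lambda$ is $O(y/|z-\zeta|^2)$. When $|z-\zeta|<y/2$ it is also $O(y^{-1}\log(y/|z-\zeta|))$. Summing over dyadic annuli gives
$$v(\Phi(z))\lesssim v_i+\sup_{r>0}\frac{\lambda(D(z,r))}r .$$
By Vitali's lemma, the preimage of the exceptional set is covered by discs with centres $x_k+\sqrt{-1}\,y_k\in\mathbb H\cap D(0,R)$ and radii satisfying $\sum r_k\lesssim1/T$.

Let $I_k=(x_k-y_k-r_k,\ x_k+y_k+r_k)$. By Koebe's theorem and quasisymmetry, the image of the part of the $k$-th disc in $\mathbb H$ has diameter $O(r_kw(I_k)/|I_k|)$. The discs with $w(I_k)\le T^{1/2}|I_k|$ therefore contribute $O(T^{-1/2})$.

From the other intervals choose a disjoint family $\{I\}$ such that each of them lies in some $5I$. The corresponding discs lie in the Carleson boxes over the intervals $5I$. By Hölder's inequality, the images of these boxes have total diameter at most
$$C\sum w(I)\le CT^{-\alpha/2}\int_{-4R}^{4R}w^{1+\alpha}.$$
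Taking $T$ large proves the claim. ∎

## 7. Proof of Theorem 1

Let $(F,f)$ be admissible, with $f$ holomorphic off $\Gamma$. We show that $a_d$ is summable for some $d$ depending only on the geometry. Proposition A then gives solutions bounded independently of $\epsilon$, and Montel's theorem gives Theorem 1.

**Lemma 5.** *Let $X(Q)\in[1,\infty]$ satisfy $X(Q^1)\le\kappa X(Q)$. Suppose there are $d,s$ such that, for every $K$,*
$$a_d(Q)\le e^{C_KX(Q)}a_K(Q^s)+\eta_K(Q)\qquad\text{whenever }X(Q)<\infty,$$
*with $\eta_K$ summable. Then $a_K/X^2$ is summable for some $K$.*

*Proof.* Apply Proposition B with this $d$ and with $2^N\ge8\kappa^2$. Let $K$ be the resulting degree.

The maximum defining $\nu^*(Q)$ is attained at an ancestor $S=Q^j$ with $\nu^*(S)=\nu(S)$. Also $X(Q)\ge\kappa^{-j}X(S)$. Since $\sum_j4^j\kappa^{2j}2^{-jN}\le2$, we get
$$\sum_Q\frac{a_K(Q)}{X(Q)^2}\lesssim\sum_{S:\ \nu(S)=\nu^*(S)}\frac{\nu(S)}{X(S)^2}.$$

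For such an $S$ with $X(S)<\infty$, (5.1) gives $a_K(S^{8+s})\lesssim\nu(S)$. Hence
$$a_d(S^8)\le e^{CX(S)}\nu(S)+\eta_K(S^8).$$
So either $\nu(S)\le\eta_K(S^8)$, or $\log(2+a_d(S^8)/\nu(S))\lesssim X(S)$. The terms of the first kind are summable by hypothesis, and those of the second kind by (5.2). ∎

Arrange the numbers of Lemma 4 as $X_{(1)}\ge\dots\ge X_{(L)}$, and put $X_{(0)}=\infty$. Each of these satisfies Lemma 4(a). Fix $s$ with $2AQ\subset2Q^s$.

We claim that for $0\le l\le L$ and all $d,K$,
$$a_{4d+2L}(Q)\le CX_{(l)}(Q)^{-\beta}a_d(Q^s)+e^{CX_{(l+1)}(Q)}a_K(Q^s)+\eta(Q).\tag{7.1}$$
Here $C$ and the summable function $\eta$ may depend on $d$ and $K$. For $l<L$ we assume $X_{(l+1)}(Q)<\infty$. For $l=L$ the middle term is absent.

To prove this, let $p$ realize $a_d(Q^s)$ and let $q$ realize $a_K(Q^s)$. Apply (4.5) on $Q^s$, with a cutoff equal to $1$ on $AQ$ and supported in $2AQ$. This gives
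$$\ell^{-1/2}\|F_{p^2}\|_{L^{4/3}(AQ)}\lesssim a_d(Q^s)+\gamma_d(Q^s).$$
Let $I$ index the $l$ largest of the $X_i(Q)$, and put
$$P=p^2\prod_{i\in I}(\zeta-c_i),\qquad\text{so that }\|P\|\asymp1 .$$
Take $\psi$ from Lemma 4(c) for the polynomial $q$. On $D_i$ with $i\in I$, use Hölder's inequality and Lemma 4(b). On each other $D_i$, Lemma 4(c) gives $|F_P|\le e^{CX_{(l+1)}(Q)}|F_q|$ wherever $\nabla\psi\ne0$. Since $\Gamma$ has zero area,
$$\int|F_P||\nabla\psi|\lesssim X_{(l)}(Q)^{-\beta}\big(a_d(Q^s)+\gamma_d(Q^s)\big)+e^{CX_{(l+1)}(Q)}a_K(Q^s).$$
A second application of (4.5), now to $P$ and $\psi$, proves (7.1).

We now prove by induction on $l$ that $a_d/X_{(l)}^2$ is summable for some $d$. This is trivial for $l=0$.

Assume it for $l$. Iterate (7.1) $t=\lceil2/\beta\rceil$ times, using Lemma 4(a) and $a_K(Q)\le2a_K(Q^1)$. This gives a degree $d^*$, **independent of $K$**, such that
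$$a_{d^*}(Q)\le C\,\frac{a_d(Q^{ts})}{X_{(l)}(Q^{ts})^2}+e^{CX_{(l+1)}(Q)}a_K(Q^{ts})+\eta'(Q),$$
with $\eta'$ summable. The first term on the right is summable by the induction hypothesis.

If $l<L$, Lemma 5 gives the assertion for $l+1$. If $l=L$, the middle term is absent, so $a_{d^*}$ itself is summable. This proves Theorem 1. ∎
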